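\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rU}{\mathrm U}
\newcommand{\End}{\operatorname{End}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\hf}{\tfrac12}
\newcommand{\ka}{\kappa}

\begin{document}
\title[The genuine unitary dual of the covers of $\rU(p,q)$]{Gelfand--Tsetlin type characters and the genuine unitary dual of the covering groups of $\rU(p,q)$}
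\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the genuine irreducible unitary representations of the universal covering group of $\rU(p,q)$, for all $p$ and $q$. An irreducible representation determines Laurent polynomials modelled on the Gelfand--Tsetlin characters of shifted super Yangians with odd simple roots. It is unitary if and only if these have only simple poles and obey one parity rule. We determine all characters with simple poles. This gives a combinatorial parametrization of the genuine unitary dual, and a character formula for each of its members.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Modules over finite $W$-algebras of type A are studied through their Gelfand--Tsetlin characters, which record the zeros and poles of the Cartan series of a shifted Yangian \cite{BK08}. Lu and Peng \cite{LP26} extended this theory to shifted super Yangians. There an odd simple root acts at the poles of its own Cartan series and leaves that series unchanged. When all simple roots are odd, this rule is a game on the square lattice (Remark \ref{rem:yangian}). In this article we show that the same game answers a classical question about $\gl_N$-modules, namely which of them are unitary.

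The unitary dual is known for the general linear groups \cite{Vo86} and the complex classical groups \cite{Ba89}, and an algorithm decides the unitarity of a given representation of a linear group \cite{ALTV20}. For $\rU(p,q)$ itself we refer to \cite{KS82,Tr01,Wo22}. Much less is known about its universal cover. As far as we know, the existing classifications concern real rank one \cite{Pu64,Kr73} or special families, such as highest weight modules \cite{EHW83,Ja83} and degenerate principal series \cite{Sa93}. We treat all \emph{genuine} representations, meaning those that do not descend to $\rU(p,q)$ even after a twist by a character. This gives the genuine unitary dual of every nonlinear connected cover of $\mathrm{SU}(p,q)$.

We need some terminology; the details are in Sections \ref{sec:K} and \ref{sec:flip}. The covering type of a genuine representation is a number $\ka\in(0,\hf)$, and one may assume that its infinitesimal character is real. The coordinates of the infinitesimal character fall into \emph{layers} $\pm x+\bZ$, with $0\le x\le\hf$. Accordingly an irreducible module $\pi$ is given by polynomials $\pi_x$ in the entries of a matrix, which is symmetric for $x=0,\hf$. We expand $\pi_x$ in certain solid minors $Q_x(k)$, indexed by the vertices $k$ of a square lattice in a half-plane:
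\[
\pi_x=\sum_m c_m\prod_k Q_x(k)^{m(k)},\qquad c_m\in\bZ_{>0}.
\]
A \emph{pole} of a term $m$ is a vertex with $m(k)<0$, and it is \emph{simple} if $m(k)=-1$. At a simple pole there is an explicit local move, the \emph{flip}. A \emph{flip class} is a finite set $C$ of monomials with simple poles that is closed and connected under flips. We write $f_C$ for the sum of its elements.

\begin{alphatheorem}[Theorems \ref{thm:int} and \ref{thm:end}]\label{thm:A}
In every layer, $C\mapsto f_C$ is a bijection from the flip classes to the irreducible characters that have only simple poles.
\end{alphatheorem}

Each vertex $k$ has a \emph{home} $o(k)\in\{0,\hf\}$, the value of $x$ for which $Q_x(k)$ is a unitary character. Given $k$, we say that $x'$ is \emph{beyond} $x$ if $|x'-o(k)|>|x-o(k)|$.

\begin{alphatheorem}[Theorem \ref{thm:main}]\label{thm:B}
A genuine irreducible module $\pi$ with real infinitesimal character is unitary if and only if the following hold.
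\begin{enumerate}
\item Every $\pi_x$ has only simple poles.
\item \emph{(Parity rule.)} For every choice of terms $m_x$ of the $\pi_x$, and every $x$ and $k$ with $m_x(k)=-1$, the sum of the $m_{x'}(k)$ over all $x'$ beyond $x$ is even.
\end{enumerate}
\end{alphatheorem}

Together these give a classification involving neither Hermitian forms nor Kazhdan--Lusztig polynomials.

\begin{alphatheorem}[Corollary \ref{cor:dual}]\label{thm:C}
The genuine irreducible unitary representations with a real infinitesimal character $\lambda$ are in bijection with the families of flip classes $(C_x)$ of type $\lambda$ that satisfy the parity rule. The representation attached to $(C_x)$ has $\pi_x=f_{C_x}$.
\end{alphatheorem}

To prove Theorem \ref{thm:B} we induce $\pi$ together with enough Stein complementary series to clear all denominators. The constituents of the result are unitary, and the relative sign of two of them that differ by a flip is a rank one problem. The main difficulty in Theorem \ref{thm:A} is the irreducibility of $f_C$. We bound its constituents by valuations compatible with the basis of irreducibles. In the two symmetric layers we also need a descent theorem for endomorphisms of induced modules.

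Testing unitarity by induction, deformation and reduction is a classical method \cite{Ba89,LMT04}, used recently for $p$-adic groups in \cite{HJLLZ24,AM25}. Parity conditions already appear in the generic unitary dual \cite{LMT04}. Expansions in solid minors, and their description by domino tilings, are due to Kenyon--Wilson \cite{KW17} and Kenyon--Pemantle \cite{KP14}. Reading Laurent coefficients as multiplicities goes back to Hernandez--Leclerc \cite{HL10}, and we use theorems of \cite{KKKO18,KK19}. We claim no priority for the general strategy, which is equally natural for linear and $p$-adic classical groups. The linear case $\ka=0$ is not treated here. The paper \cite{LP26} provides the model for our characters, but its theorems are not used in the proofs.

Section \ref{sec:K} describes the Grothendieck groups, and Section \ref{sec:int} the intertwining operators. Section \ref{sec:char} introduces the characters and the valuations. We prove Theorem \ref{thm:A} in Section \ref{sec:flip}, and Theorems \ref{thm:B} and \ref{thm:C} in Section \ref{sec:unit}. The descent theorem is proved in Appendix \ref{sec:app}.

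\section{Grothendieck groups}\label{sec:K}
\subsection{Preliminaries}
Let $N=p+q$ and $\varrho=(N-1)/2$. After a twist by a real power of the determinant, the weights of a genuine irreducible unitary representation lie in
\begin{equation}\label{eq:wts}
(\ka+\varrho+\bZ)^p\times(-\ka+\varrho+\bZ)^q,\qquad 0<\ka<\hf .
\end{equation}
The unitary dual is obtained by irreducible unitary induction from the known duals of the groups $\GL_n(\bC)$ and from representations with real infinitesimal character \cite[Thm.~16.10]{Kn86}. So we fix $\ka$ and $p-q$. A \emph{module} is a Harish-Chandra module of finite length, with weights in \eqref{eq:wts}, whose constituents have real infinitesimal characters. We allow $pq=0$, and write $\mathbf 1$ for the trivial module of $\rU(0)$. The kernel of the covering acts by a unitary character, so the usual theory of induction and intertwining operators applies \cite{Wo74,Wa92}.

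We write $\times$ for normalized parabolic induction for the groups $\GL_n(\bC)$, and $\sigma\rtimes\pi$ for the module induced from a representation $\sigma$ of $\GL_n(\bC)$ and a module $\pi$. Put $\nu=|\det|^2$. We use the following standard facts \cite{Kn86,Vo84}.
\begin{itemize}
\item[(U1)] Every irreducible module is Hermitian, since the group has equal rank. Hence a multiplicity free Hermitian module is an orthogonal sum of irreducibles, and a Hermitian module with only scalar endomorphisms is irreducible.
\item[(U2)] If $\sigma$ is unitary, the induced form on $\sigma\rtimes\pi$ is definite exactly when the form on $\pi$ is.
\item[(U3)] Let $\sigma_t$ be a continuous family of products of characters. Unitarity of $\sigma_t\rtimes\pi$ is constant on an interval of irreducibility. If it holds there, all constituents at the endpoints are unitary.
\end{itemize}
For a unitary character $\sigma$ of $\GL_n(\bC)$ we also need the following \cite{Vo86,Sa95}.
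\begin{itemize}
\item[(G1)] The Stein representation $\sigma\nu^t\times\sigma\nu^{-t}$ is irreducible and unitary for $|t|<\hf$. Products of irreducible unitary representations are irreducible.
\item[(G2)] The representation $\sigma\nu^{\pm1}\times\sigma$ has length two. The intertwining operator $A(s)$ exchanging the factors of $\sigma\nu^{\pm1}\times\sigma\nu^s$ can be scaled so that $A(s)$ and $sA(s)^{-1}$ are holomorphic, and neither is invertible, at $s=0$.
\end{itemize}

\subsection{Separation of layers}
Let $\cK$ be the sum over $N$ of the Grothendieck groups of modules. For real $a,b$ with $a+b\in\bZ$, induction with the character $z^a\bar z^{-b}$ of $\bC^\times$ is an operator $X_{ab}=X_{ba}$ on $\cK$. It adds the coordinates $a,b$ to the infinitesimal character. These operators commute.

For $0\le x\le\hf$ let $R_x$ be the polynomial ring over $\bZ$ in the $X_{ab}$ with \emph{row} index $a\in x+\bZ$ and \emph{column} index $b\in-x+\bZ$. We call $0$ and $\hf$ the \emph{end} layers and the others \emph{interior}. For interior $x$, the ring $R_x$ is the Grothendieck ring of the representations of the groups $\GL_n(\bC)$ with these coordinates. Let $\cK_\ka\subset\cK$ be spanned by the modules with all coordinates in $\pm\ka+\bZ$.

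\begin{prop}\label{prop:sep}
For an end layer $x$, the map $f\mapsto f\cdot\mathbf 1$ identifies $R_x$ with the Grothendieck group of the modules with $p=q$ and all coordinates in $x+\bZ$. Thus every $R_x$ has a basis of irreducibles. Multiplication $\bigotimes_{x\ne\ka}R_x\otimes\cK_\ka\to\cK$ is an isomorphism, and takes the tensor products of irreducibles to the irreducibles.
\end{prop}
\begin{proof}
List the coordinates of an infinitesimal character $\lambda$ coset by coset, decreasingly within each coset, in the order
\[
x_1,\dots,x_r,\ 0,\ \hf,\ \ka,\ -\ka,\ -x_r,\dots,-x_1 .
\]
Then $\lambda$ is dominant for its integral roots. Let $K=\GL_p\times\GL_q$. The functor of global sections is exact on twisted $K$-equivariant $\mathcal D_\lambda$-modules on the flag variety. The irreducible modules correspond to the simple objects whose $\tau$-invariant contains no singular root \cite{BB93}.

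The $K$-orbits are indexed by the ways of joining some of the $N$ positions in pairs and marking the others with signs \cite{Ya97}. The stabilizers are connected, and their reductive quotients are tori with one factor for each pair and each sign. So an orbit carries a twisted local system, necessarily unique, exactly when each $+$ lies in $\ka+\bZ$, each $-$ lies in $-\ka+\bZ$, and each pair has integral sum. The standard object then has class $\prod X_{ab}\cdot v$. Here the product is over the pairs, and $v$ is the generalized Verma module, possibly zero, given by the marked coordinates \cite{HMSW87}.

These orbits lie in a locally closed subvariety that splits as a product. Indeed, the orbits whose first $j$ positions are joined to the last $j$ form the preimage of the open orbit on a two-step flag variety, with stabilizer $\GL_j\times\GL_{p-j}\times\GL_{q-j}$. This splits off the flag variety of the real group $\GL_j(\bC)$. Next, the orbits whose first $2j$ positions are joined among themselves lie over a closed orbit of a Grassmannian. Its stabilizer acts on the fibre through $(\GL_j\times\GL_j)\times(\GL_{p-j}\times\GL_{q-j})$, which splits off the flag variety of $\rU(j,j)$. Apply the first step to $x_1,\dots,x_r$ and the second to $0,\hf$. The standard objects and the simple objects become external products, so the multiplicities multiply. Each singular root belongs to a single factor. The assertions follow.
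\end{proof}

\subsection{The layer $\ka$}\label{ssec:special}
Fix a bounded real interval $J$, and write $J_t=J+[-t,t]$. For a large $r$, choose $r$ consecutive rows $L\subset\ka+\bZ$ to the left of $J_4$, and $r+p-q$ consecutive columns $L'\subset-\ka+\bZ$ to the right of $J_4$. Let $\cK_\ka^J\subset\cK_\ka$ be the part with coordinates in $J_4$.

\begin{prop}\label{prop:iota}
There is an embedding $\iota:\cK_\ka^J\to R_\ka$ which commutes with $X_{ab}$ for $a,b\in J_4$ and takes irreducibles to irreducibles. Its image consists of the polynomials with indices in $J_4\cup L\cup L'$ that are multilinear and alternating in the rows $L$ and in the columns $L'$.
\end{prop}
\begin{proof}
The relevant orbits now fill the open set of flags whose $p$-dimensional member is the graph of a map $\bC^p\to\bC^q$. The twist is trivial there. So the simple objects are the intersection complexes of the orbits of two Borel subgroups on $p\times q$ matrices.

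Adjoin $L,L'$ to the coordinates, and map $\GL_{p+r}$ to its corner belonging to the $p$ largest rows and the $q$ smallest columns. This map is smooth with connected fibres. Pullback therefore takes simple objects to simple objects or to zero. It yields exactly those simple objects for $\GL_{p+r}(\bC)$ whose $\tau$-invariant contains the simple roots of $L$ and $L'$, and it does not change the rest of the $\tau$-invariant. This defines $\iota$ and gives its image.

A standard object goes to the alternating sum over the Bruhat cells above its orbit. Thus $\iota(\prod X_{ab}\cdot v)=\prod X_{ab}\cdot D_v$. If $A,B$ are the marked rows and columns, then $D_v$ is, up to a sign depending only on $v$, the minor on $(A\cup L)\times(B\cup L')$ with the block $A\times B$ replaced by zero. So $\iota$ commutes with the $X_{ab}$. It is injective, because for large $r$ these images are nonzero and have no monomial in common.
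\end{proof}

Let $\pi$ be irreducible with coordinates in $J$. For $x\ne\ka$ we let $\pi_x\in R_x$ be its factor in Proposition \ref{prop:sep}. We let $\pi_\ka\in R_\ka$ be the image under $\iota$ of the remaining factor, and from now on we identify $\cK_\ka^J$ with its image.

\subsection{Central minors}
A \emph{vertex} is a pair $k=(u,v)$ in $\hf\bZ$ whose \emph{size} $v-u$ is a positive integer. Its \emph{vertical} and \emph{horizontal} neighbours are
\[
k_N=(u-\hf,v+\hf),\quad k_S=(u+\hf,v-\hf);\qquad k_E=(u+\hf,v+\hf),\quad k_W=(u-\hf,v-\hf).
\]
Put $o(k)=0$ if $u\notin\bZ$ and $o(k)=\hf$ otherwise. The other end layer is the \emph{far end} of $k$.

For interior $x$, let $Q_x(k)$ be the character of $\GL_{v-u}(\bC)$ with rows $(x+\bZ)\cap(u,v)$ and columns $(-x+\bZ)\cap(u,v)$. By the Weyl character formula, its class is the corresponding minor of $(X_{ab})$, with rows increasing and columns decreasing. We have $Q_x(k)=\sigma\nu^{x-o(k)}$ for a unitary character $\sigma$, and this defines $Q_x(k)$ in the end layers too. Put $Q'_x(k)=Q_x(k)\nu^{-1}$ if $o(k)=0$, and $Q'_x(k)=Q_x(k)\nu$ otherwise. At the far end, $Q(k)$ and $Q'(k)$ are Hermitian duals and have the same class. For all other $x$ there is a Stein representation $\St_x(k)$ with class $Q_x(k)^2$. With $Q=1$ in size zero, the Desnanot--Jacobi identity reads
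\begin{equation}\label{eq:ex}
Q(k)Q'(k)=Q(k_E)Q(k_W)+Q(k_N)Q(k_S).
\end{equation}
We put $y_k=Q(k_N)Q(k_S)/\big(Q(k_E)Q(k_W)\big)$.

Let $x$ be interior and take $2n$ consecutive indices, with $n$ large. The resulting ring of functions on $n\times n$ matrices is a unipotent coordinate ring of type A. Its dual canonical basis is the basis of irreducibles, since both are given by the same Kazhdan--Lusztig polynomials \cite{Br06}. The $Q(k)$ form a cluster with exchange relations \eqref{eq:ex} \cite{Sc06,KW17}. We quote two theorems.
\begin{itemize}
\item[(K1)] The monomials in any cluster are irreducible \cite{KKKO18}.
\item[(K2)] Let $\hat y_k$ be $y_k$ or $y_k^{-1}$ according to $o(k)$. The Laurent expansion of an irreducible $\tau$ has terms $g,g'$ such that every term equals $g\prod\hat y_k^{e_k}=g'\prod\hat y_k^{-e'_k}$ with all $e_k,e'_k\ge0$. Each of $g,g'$ determines $\tau$ \cite{KK19}.
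\end{itemize}
In particular $Q'(k)\times Q(j)$ is irreducible for $j\ne k$. By twisting, such statements about representations of $\GL_n(\bC)$ hold in the end layers as well.

\section{Intertwining operators}\label{sec:int}
In this section $x$ is an end layer and $\sigma=Q_x(k)$ with $o(k)=x$. Choose $\sigma'=\sigma\nu^{\pm1}$ so that the constituent $M$ of $\sigma'\times\sigma$ with a one-dimensional $K$-type is a submodule, and let $M'$ be the quotient. Up to Hermitian duality, $M$ and $M'$ are the two terms of \eqref{eq:ex}.

\subsection{Descent}
\begin{thm}\label{thm:desc}
Let $X$ be a module and $\phi\in\End(\sigma\rtimes X)$. If $1_{\sigma'}\rtimes\phi$ preserves $M\rtimes X$, then $\phi=1_\sigma\rtimes\phi_0$ for some $\phi_0\in\End X$.
\end{thm}
We then say that $\phi$ \emph{descends along} $\sigma$. The proof is in Appendix \ref{sec:app}. By (G1), the factors of a product of unitary characters can be reordered, uniquely up to a scalar.

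\begin{cor}\label{cor:desc}
Let $\sigma_i=Q_x(k_i)$ for distinct vertices $k_i$ with home $x$, and let $\pi$ be irreducible. An endomorphism of $\sigma_1^n\times\dots\times\sigma_r^n\rtimes\pi$ that descends along each $\sigma_i^n$ is a scalar.
\end{cor}
\begin{proof}
Let $U$ be a product of such characters different from $\sigma$, and let $\phi\in\End(\sigma\rtimes X)$. We claim that if $1_U\rtimes\phi$ descends along $\sigma$, then so does $\phi$. By (K1), moving $U$ to the left is an isomorphism $\sigma'\times\sigma\times U\cong U\times\sigma'\times\sigma$. It takes $M\times U$ to $U\times M$, because $M\times U$ and $M'\times U$ are distinct irreducibles. The hypothesis thus shows that $1_U\rtimes1_{\sigma'}\rtimes\phi$ preserves $U\times M\rtimes X$. Induction is exact and faithful, so Theorem \ref{thm:desc} applies.

Now suppose that the given endomorphism descends along $\sigma^j\times U$, with $j<n$. It also descends along $\sigma^{j+1}$. Cancelling $\sigma^j$ and using the claim, we see that it descends along $\sigma^{j+1}\times U$. Eventually it comes from $\End\pi=\bC$.
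\end{proof}

\subsection{Signs}
The standard operator $J_X(s):\sigma\nu^s\rtimes X\to\sigma\nu^{-s}\rtimes X$ is meromorphic in $s$ and natural in $X$. Call $X$ \emph{$\sigma$-scalar} if the leading term of $J_X(s)$ at $s=0$ is a scalar $c(X)\in\bC^\times s^{\bZ}$. Nonzero subquotients of $X$ are then $\sigma$-scalar with the same $c$.

\begin{lem}\label{lem:sign}
\begin{enumerate}
\item If $\sigma\times\xi$ is irreducible and $X$ is $\sigma$-scalar, then so is $\xi\rtimes X$, and $c(\xi\rtimes X)=\gamma(\xi)c(X)$ with $\gamma(\xi)$ independent of $X$.
\item We have $\gamma(M)=-\gamma(M')$.
\item An irreducible $X$ is $\sigma$-scalar if and only if $\sigma\rtimes X$ is irreducible.
\item If all constituents of $X$ are $\sigma$-scalar, with values $\pm c$, then for large $n$ the module $\sigma^n\rtimes X$ splits according to this sign.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The operator factors as $J(\xi,\sigma\nu^{-s})\circ(1\rtimes J_X(s))\circ J(\sigma\nu^s,\xi)$. The outer factors, which come from a general linear group, have invertible leading coefficients. Hence $\gamma(\xi)$ is $(-1)^{b(\xi)}$ times the leading term of the scalar $J(\xi,\sigma\nu^s)J(\sigma\nu^s,\xi)$, where $b(\xi)$ is the order of $J(\xi,\sigma\nu^s)$ at $0$.

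(2) This scalar is the same for both subquotients of $\sigma'\times\sigma$. After scaling, $J(\sigma'\times\sigma,\sigma\nu^s)$ is the product of the operator $A(s)$ in (G2) and a holomorphic invertible operator. Its orders on $M$ and $M'$ therefore lie in $\{0,1\}$. They are different, since neither $A(s)$ nor $sA(s)^{-1}$ is invertible at $0$.

(3) Let $X$ be $\sigma$-scalar. A map $M\rtimes X\to M'\rtimes X$ intertwines the operators $J(s)$, so it vanishes by (2). By Theorem \ref{thm:desc} every endomorphism of $\sigma\rtimes X$ is then a scalar, and (U1) applies. The converse is Schur's lemma.

(4) Let $Y$ be an extension of irreducibles $A,B$ with $c(A)=-c(B)$. Then $\sigma\rtimes A$ and $\sigma\rtimes B$ are nonisomorphic irreducibles, so a nonzero endomorphism of $\sigma\rtimes Y$ cannot vanish on both. The leading term of $J_Y(s)$ therefore has the two eigenvalues $\pm c$, and $\sigma\rtimes Y$ splits. By the long exact sequences for $\operatorname{Ext}$ and induction on the length, some power of $\sigma$ splits every extension between modules of opposite signs.
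\end{proof}

\section{Characters}\label{sec:char}
\subsection{Laurent expansions}
In an end layer $x$ we call the vertices with home $x$ \emph{sites}, and the others \emph{faces}. A \emph{monomial} is a finite product $m=\prod Q(k)^{m(k)}$ with integer exponents, where in an end layer we require $m(z)\in\{0,1\}$ for each face $z$. It is \emph{effective} if it has no pole. Its \emph{weight} is the signed multiset of its row and column indices.

\begin{prop}\label{prop:laurent}
Effective monomials are irreducible. Every $f\in R_x$ is uniquely an integral combination of monomials, and the coefficients are nonnegative if $f$ is irreducible.
\end{prop}
\begin{proof}
Each $X_{ab}$ is the corner entry of a central minor whose other entries have smaller $|a-b|$. Its cofactor is a central minor, which belongs to a site in the case of an end layer. By induction on $|a-b|$, and by \eqref{eq:ex} at the faces, every $f$ is a combination of monomials. For interior $x$ the rest follows from (K1).

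Let $x$ be an end layer and $b$ a site. The degenerate principal series $Q(b)\rtimes\mathbf 1$ is irreducible, since its coordinates are not in $\pm\ka+\bZ$ \cite{Sa93}. By Lemma \ref{lem:sign}(1) and (3), all products of the $Q(b)$ are irreducible. They are distinct, so the $Q(b)$ are algebraically independent. The $Q(z)^2$ are distinct irreducible binomials in them, so the monomials are linearly independent.

Suppose that an effective monomial with set of faces $T$ has a constituent $f$. Then $f\prod_TQ(z)$ is a partial sum of the $2^{|T|}$ terms of a monomial multiple of $\prod_TQ(z)^2$. By uniqueness of the expansion of $f$, it is divisible by this product of binomials in $\bZ[Q(b)^{\pm1}]$. Comparing Newton polytopes, it is the whole sum. This proves irreducibility. Positivity follows by clearing denominators.
\end{proof}

\subsection{Valuations}
We define two families of additive functions on monomials. Let $\alpha\le\beta$ lie in $\pm x+\bZ$. If $\beta-\alpha\in\bZ$, let $h_{\alpha\beta}(Q(k))$ be the number of the two index sets of $Q(k)$ that contain both $\alpha$ and $\beta$. If $\alpha<\beta$ and $\alpha+\beta\in\bZ$, let $d_{\alpha\beta}(Q(k))$ be the number of ways in which one index set contains $\alpha$ and the other contains $\beta$. For $f\in R_x$, let $h_{\alpha\beta}(f)$ be the minimum and $d_{\alpha\beta}(f)$ the maximum over the terms of $f$.

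\begin{prop}\label{prop:val}
If an irreducible $\tau$ occurs in $f\in R_x$, with a coefficient of either sign, then $h_{\alpha\beta}(\tau)\ge h_{\alpha\beta}(f)$ and $d_{\alpha\beta}(\tau)\le d_{\alpha\beta}(f)$. Moreover:
\begin{enumerate}
\item $h_{\alpha\beta}(f)$ is the least multiplicity of the index $\beta$ in a generic translate of $f$ under the general linear group on the indices $\alpha,\alpha+1,\dots,\beta$;
\item $d_{\alpha\beta}(f)$ is the degree in $t$ of $f$ after the substitution $X_{ab}\mapsto X_{ab}+tu_av_b$ for $a\in\alpha-\bZ_{\ge0}$ and $b\in\beta+\bZ_{\ge0}$, with $u,v$ generic.
\end{enumerate}
\end{prop}
\begin{proof}
We restrict the indices to a large interval. Translation functors act on $R_x$ by the derivations $E_a,F_a$ that change an index $a$ into $a+1$ and back. They form an $\mathfrak{sl}_2$-categorification. If $n=n(\tau)$ is maximal with $F_a^n\tau\ne0$, then $F_a^n\tau$ is a multiple of an irreducible $\tau^\flat$. The pair $(n,\tau^\flat)$ determines $\tau$, and $\tau$ occurs in $E_a^n\tau^\flat$ \cite[\S5]{CR08}.

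Call a subspace \emph{based} if it is spanned by irreducibles. Let $\cF$ be based and $E_a$-stable. We claim that $\cF'=\{f\mid F_a^jf\in\cF\text{ for all }j\ge0\}$ is based. Take $f\in\cF'$, and a $\tau$ occurring in $f$ with $n=n(\tau)$ maximal. Then $\tau^\flat\in\cF$. As $\tau^\flat$ is a lowest weight vector, every $F_a^jE_a^n\tau^\flat$ lies in $\cF$. By positivity so does $F_a^j\tau$. Thus $\tau\in\cF'$, and we subtract it from $f$ and continue.

The space $\cF'$ is stable under $F_a$, and under each $E_b$ that preserves $\cF$. The roles of $E$ and $F$ can be exchanged. Iterating, if a based $\cF$ is stable under a Borel subgroup of a group $H$ generated by such operators, then $\bigcap_{g\in H}g\cF$ is based.

We apply this twice. First, let $\cF$ be the span of the irreducibles in which $\beta$ has multiplicity at least $c$, and let $H$ be the group in (1). Second, let the extreme indices be $\alpha_0\in\alpha+\bZ$ and $\beta_0\in\beta+\bZ$, and let $\cF$ consist of the polynomials of degree at most $c$ in $X_{\alpha_0\beta_0}$. This space is based, because the Langlands exponents of the constituents of a standard module are dominated by its own. Here $H$ acts on the indices $\alpha_0,\alpha_0+1,\dots,\alpha$ and on $\beta,\beta+1,\dots,\beta_0$, and the Borel subgroup moves indices inwards.

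Hence the two valuations described in (1) and (2) have based level sets. Their value on a combination of irreducibles is therefore the extreme of the individual values. By the Cauchy--Binet formula they agree with $h$ and $d$ on the $Q(k)$. Clearing denominators and using Proposition \ref{prop:laurent}, they agree with $h$ and $d$ on all of $R_x$.
\end{proof}

Let $x$ be interior, and number the indices consecutively by integers. A vertex becomes an interval $[i,j]$ with an even number of elements. Both $h$ and $d$ become the function $w_{i,j}(m)$, the total exponent of the vertices containing $[i,j]$. For $k=[i,j]$ we have
\begin{equation}\label{eq:w}
m(k)=(w_{i,j}+w_{i-1,j+1})-(w_{i-1,j}+w_{i,j+1}),
\end{equation}
while the right side vanishes for intervals with an odd number of elements. We attach these four functions to the edges from $k$ to $k_S,k_N,k_W,k_E$. Thus vertical edges carry $d$, and horizontal edges carry $h$. Multiplication by $y_k$ adds $1$ on the four edges at $k$ and changes nothing else.

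Let $V$ and $V^+$ be the sets of vertices $(u,v)$ with $u,v\in J_2$ and $u,v\in J_3$, respectively.

\begin{lem}\label{lem:far}
If $\pi$ has coordinates in $J$, then $\pi_x$ involves only vertices in $V$ for $x\ne\ka$, and the poles of $\pi_\ka$ outside $V$ are simple.
\end{lem}
\begin{proof}
The first assertion follows from the proof of Proposition \ref{prop:laurent}. Let $k=[i,j]\notin V$. By symmetry we may assume that the index $i+1$ lies to the left of $J$. Adding \eqref{eq:w} for $i-1,i,i+1$ gives
\[
m(k)=(w_{i+1,j}+w_{i-2,j+1})-(w_{i+1,j+1}+w_{i-2,j}).
\]
The first two terms are nonnegative by Proposition \ref{prop:val}(1). One of $i+1,i-2$ is a row and the other a column. To the left of $J$, the polynomial $\pi_\ka$ involves no columns and is alternating in the rows. By Proposition \ref{prop:val}(2), the last two terms have sum at most $1$.
\end{proof}

\section{Flip classes}\label{sec:flip}
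\subsection{Definitions}
\begin{dfn}
Let $x$ be interior. An \emph{oriented monomial} is a monomial $m$ with simple poles, together with a sign $\epsilon_k$ at each pole such that $my_k^{\epsilon_k}$ again has simple poles. The sign is forced if $k$ has a neighbouring pole. The \emph{flip} at a pole $k$ replaces $m$ by $my_k^{\epsilon_k}$, reverses $\epsilon_k$, gives the new poles their forced signs, and keeps the other signs. A \emph{flip class} is a finite nonempty set of oriented monomials that is closed and connected under flips.
\end{dfn}

\begin{rem}\label{rem:yangian}
Take the shifted super Yangian of \cite{LP26} with an alternating parity sequence $(\mathfrak s_i)$, and put $H_i=D_i^{-1}D_{i+1}$. Lowering an $\ell$-weight at a pole $c$ of $H_i(t)$ multiplies $D_i$ and $D_{i+1}$ by $(t-c-\mathfrak s_i)/(t-c)$; see \cite[\S4.4 and \S5.3]{LP26}. Place the order of $H_i$ at $c$ on the vertex $(i/2,\,c+\mathfrak s_i/4)$, suitably translated. Then this lowering is multiplication by $y_k^{\mathfrak s_i}$.
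\end{rem}

\begin{dfn}
Let $x$ be an end layer. The \emph{corners} of a face are its four neighbours. Two sites are \emph{adjacent} if they are corners of two common faces. The \emph{formal flip} at a site $b$ replaces $m(z)$ by $1-m(z)$ on the faces at $b$. It adds $m(z)+m(z')-1$ to the exponent of the adjacent site that shares the faces $z,z'$ with $b$. Vertices of size zero are ignored. A \emph{flip} is a formal flip at a pole. A \emph{flip class} is a finite nonempty set of monomials with simple poles that is closed and connected under flips.
\end{dfn}

In an interior layer, adjacent means neighbouring. In all layers flips are involutions, and flips at nonadjacent poles commute. A path of flips is \emph{reduced} if any two flips at the same vertex have a flip at an adjacent vertex between them. Shortest paths are reduced. We order the flips of a reduced path by the transitive closure of the relation ``earlier and at an adjacent vertex''. Every linear extension of this order is again a path. In particular, any interval of the order can be performed consecutively. A \emph{longest chain} means one of maximal length with the given endpoints.

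\subsection{Interior layers}
\begin{lem}\label{lem:two}
On a flip class in an interior layer, the function $w$ of each edge takes at most two values.
\end{lem}
\begin{proof}
Consider a reduced path. If $q$ covers $p$, we may perform them consecutively. Then $p$ lowers the exponent at $q$, and $q$ raises the exponent at $p$. So along a chain of covers the signs alternate, and the steps are alternately horizontal and vertical.

Let $p<q<r<s$ be consecutive in a longest chain, with the first and third steps opposite. Any other chain from $p$ to $s$ has three steps along the same axes, so it is the mirror image of this one. Suppose that the mirror image does not occur. Then $p,q,r,s$ can be performed consecutively, around a unit square. After this the vertex of $p$ is again a pole with the same sign, and the four flips can be repeated forever. This contradicts finiteness. Hence in a longest chain the horizontal steps can be permuted freely, and so can the vertical ones.

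A longest chain between two flips at the same vertex $k$ uses all four directions, and its first and last steps lie on different axes. So all four neighbours of $k$ are flipped in between. Thus the flips at the two ends of an edge alternate. Consecutive ones are joined by a chain with an odd number of covers, so they have opposite signs.
\end{proof}

At a pole of sign $+$, all four edges therefore take their minimal value on $C$, and at a pole of sign $-$ they take their maximal value. In particular, an element of $C$ is determined by its underlying monomial.

\begin{thm}\label{thm:int}
Theorem \ref{thm:A} holds in the interior layers.
\end{thm}
\begin{proof}
Let $C$ be a flip class and $S$ the set of its poles. For each $k$, the terms of $f_C$ with a pole at $k$ are paired by the flip. By \eqref{eq:ex}, $f_C$ lies in $R_x[Q(j)^{-1}\mid j\ne k]$. The $Q(k)$ are distinct primes, so $f_C\in R_x$.

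Let $\tau$ be an irreducible occurring in $f_C$, and let $m'$ be a term of $\tau$. We claim that $m'=m\prod_{k\in S}y_k^{e_k}$ with $m\in C$. By (K2) this holds with $k$ unrestricted. If some constituent had a negative power of $\hat y_k$ with $k\notin S$, then so would its term $g$, and a minimal such $g$ could not cancel in $f_C$. Positive powers are excluded in the same way, using $g'$.

Choose $m$ with $\sum|e_k|$ minimal, and suppose that $e\ne0$. Let $|e_k|$ be maximal. If $e_k>0$, the edges at $k$ are not all minimal at $m$, for otherwise we could flip at $k$ towards $m'$. By \eqref{eq:w} and $m(k)\ge-1$, some vertical edge $kj$ is maximal. Proposition \ref{prop:val} gives $e_k+e_j\le0$, so $e_j=-e_k$. Similarly, if $e_k<0$ there is a minimal horizontal edge $kj$ with $e_j=-e_k$. We obtain a closed walk in $S$ that alternates between maximal vertical and minimal horizontal edges. The alternating sum of $w$ along it is invariant under flips. So each summand is constant on $C$, which is absurd for an edge at a pole.

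Thus all terms of $\tau$ lie in $C$. Expanding $\tau$ in the cluster mutated at $k$ shows that its coefficients are invariant under the flip at $k$. So $\tau$ is a multiple of $f_C$, and hence equals $f_C$.

Conversely, let $\tau$ be irreducible with simple poles, and let $T$ be a set of pairwise nonadjacent vertices. By (K1) for the cluster mutated at $T$, the element $\tau$ is uniquely a nonnegative combination of \emph{$T$-cubes} $m\prod(1+y_k)$, where $k$ runs over the poles of $m$ in $T$. Given an oriented monomial $m$, choose $T$ containing its isolated poles. Let $n(m)$ count the $T$-cubes that contain $m$ with the given signs. This does not depend on $T$, since the other signs are forced. We have $\tau=\sum n(m)m$.

Let $m'$ be the flip of $m$ at $j$, with $n(m)>0$. The vertex $j$ and the isolated poles of $m$ and of $m'$ together form an admissible $T$, and the same $T$-cubes are counted for both. A forced sign at another common pole $k$ is the same in $m$ and $m'$, because both lie in a $\{j,k\}$-cube. So $n(m')=n(m)$. Therefore $\tau$ is a sum of irreducibles $f_C$, and it equals one of them.
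\end{proof}

\subsection{End layers}
Let $x$ be an end layer. For a face $z=(\alpha,\beta)$ write $h_z=h_{\alpha\beta}$ and $d_z=d_{\alpha\beta}$. In size zero, $h_z$ depends only on the weight. From the definitions,
\begin{equation}\label{eq:hd}
d_z(m)=h_z(m)+m(z),\qquad 2m(b)=h_{b_N}+h_{b_S}-d_{b_E}-d_{b_W}.
\end{equation}
So a monomial of given weight is determined by the integers $H_z=h_z+d_z$.

Choose square roots of the $Q(b)$. Let $t_{b,z}$ be $Q(z)$ divided by the square roots at the two corners of $z$ adjacent to $b$. The formal flip at $b$ multiplies $m$ by $\prod_zt_{b,z}^{1-2m(z)}$, and $t_{b,z}$ changes only $H_z$. It follows that a formal flip at a vertical corner of $z$ fixes $h_z$, and acts on $H_z$ by $2j\leftrightarrow2j+1$. A formal flip at a horizontal corner fixes $d_z$, and acts by $2j+1\leftrightarrow2j+2$.

A \emph{pair} at $b$ is the sum of a monomial with $m(b)=-1$ and its flip.

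\begin{lem}\label{lem:pair}
A pair at $b$ is irreducible if its exponents at the other sites are nonnegative, and large near $b$. If $\tau$ is irreducible with at most a simple pole at $b$, then a multiple of $\tau$ by a monomial in the other sites is a sum of such pairs and effective monomials.
\end{lem}
\begin{proof}
In an interior layer, take a monomial with a pole of sign $+$ at $b$, exponents $0$ or $-1$ at $b_N,b_S$, exponents $1$ or $0$ at $b_E,b_W$, and large exponents at the nearby sites. Its flip class consists of two cubes joined by the flip at $b$. Twist the corresponding irreducible representation into the layer $x$ and induce. By \eqref{eq:ex} each cube sums to a single monomial, and the two form a pair. Every pair in the statement arises in this way, so it is the class of a module. It is irreducible, since neither term lies in $R_x$.

Clear the other denominators of $\tau$, and let $U$ be the product of the $Q(b')$ over the sites adjacent to $b$. By \eqref{eq:ex}, $U$ is a term of $Q(b_E)^2Q(b_W)^2$. So the constituents of $U\tau$ occur in $Q'(b)\cdot Q(b_E)Q(b_W)Q(b)\tau$. This is $Q'(b)$ times a sum of effective monomials, and it expands into pairs and effective monomials.
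\end{proof}

Consequently $f_C\in R_x$ for every flip class, and an irreducible with simple poles is a sum of elements $f_C$. It remains to show that $f_C$ is irreducible.

\begin{lem}\label{lem:ice}
Let $C$ be a flip class. There are integers $c_z$ such that, with
\[
a_z=h_z-c_z,\qquad \bar a_z=c_z+1-d_z,\qquad \Sigma_b=a_{b_N}+a_{b_S}+\bar a_{b_E}+\bar a_{b_W},
\]
we have $a_z,\bar a_z\ge0$ on $C$, and the constants $\mu_b=2m(b)+2-\Sigma_b$ are nonnegative and vanish at the poles of $C$. In size zero $a_z=0$, and $a_z=1$ for almost all other faces.
\end{lem}
\begin{proof}
If adjacent sites are poles of $m\in C$, then $m(z)=1$ on both common faces. Indeed, if both exponents were $0$, a flip would create a double pole. If they were different, the two flips could alternate forever, and $H_z$ would be unbounded.

Let $p<q<r$ be consecutive in a longest chain of a reduced path, and suppose that their sites are corners of a face $z$. The flips strictly between $p$ and $r$ form an antichain. Performing $q$ first or last among them, we see that $m(z)=1$ both after $p$ and before $r$. So a second corner of $z$ is flipped in between. Hence, in a longest chain, perpendicular consecutive steps can be exchanged, and a step followed by its reverse can be rotated. If the chain contains two opposite steps, they can therefore be brought together and moved to the beginning.

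Let $p$ and $q$ be flips at adjacent corners of $z$, with no flip at a corner between them. By the above $q$ covers $p$, so $H_z$ is odd between them. Thus $H_z$ cannot pass through an even value along a reduced path, and its values on $C$ lie in a set $\{2c,2c+1,2c+2\}$. Let $c_z$ be the least such $c$; in size zero put $c_z=h_z$. The three values correspond to $(a_z,\bar a_z)=(0,1),(0,0),(1,0)$, and each $\bar a_z$ vanishes somewhere on $C$. The number $\mu_b$ is constant by \eqref{eq:hd}. At a pole $\Sigma_b=0$, so $\mu_b=0$.

Suppose that $b$ is never a pole and $\mu_b<0$. Then $\Sigma_b\ge3$ on $C$. Its parity is constant and $\bar a_{b_E}$ vanishes somewhere, so exactly one of its four terms vanishes at each $m\in C$. Take a shortest path on which this zero moves from $b_E$ to $b_W$. It does so by two flips $p,q$ at the horizontal corners of $b_N$, or of $b_S$. If $p<q$, a longest chain between them has two perpendicular steps, and exchanging them if necessary gives a flip at $b$. Otherwise $q$ can be performed before $p$, which gives $\Sigma_b=1$. Both are impossible.
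\end{proof}

Let $\gamma_k$ be the function in Lemma \ref{lem:sign} for $\sigma=Q(k)$, extended multiplicatively to monomials.

\begin{lem}\label{lem:gamma}
Let $m,m'$ have the same weight. Then $\gamma_k(m')=-\gamma_k(m)$ on a finite set $T$ of sites, and $\gamma_k(m')=\gamma_k(m)$ elsewhere. After the formal flips at $T$, the functions $h_z,d_z$ of $m$ agree with those of $m'$ modulo $2$.
\end{lem}
\begin{proof}
For a vertex $j\ne k$, both terms of \eqref{eq:ex} are constituents of the $\sigma$-scalar module $Q(j)\times Q'(j)\rtimes\mathbf 1$, so $\gamma_k(y_j)=1$. For a face $z$, both terms have value $\gamma_k(Q(z))^2$. Also $\gamma_k(y_k)=-1$ by Lemma \ref{lem:sign}(2). Hence a formal flip at $b$ changes the sign of $\gamma_b$ and preserves the other $\gamma_k$.

Take a face $z$ of maximal size at which $(h_z,d_z)$ differ modulo $2$. By \eqref{eq:hd} at $z_N$, only $d_z$ differs. If $z$ has size at least two, the formal flip at $z_S$ corrects this and otherwise affects only smaller faces. In size one, \eqref{eq:hd} shows that the discrepancy is constant along the whole row, so it vanishes. After finitely many formal flips, the two monomials thus differ by powers of the $y_z$, each of which adds $2$ to $h_z$ and $d_z$.
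\end{proof}

\begin{thm}\label{thm:end}
Theorem \ref{thm:A} holds in the end layers.
\end{thm}
\begin{proof}
Let $\tau$ be irreducible with simple poles. For a large finite set of sites and a large $n$, put $\Pi=\prod_jQ(j)^n\rtimes\tau$ and $\Pi_k=\prod_{j\ne k}Q(j)^n\rtimes\tau$. By Lemma \ref{lem:pair}, each constituent of $\Pi_k$ belongs to one flip class in $\tau$. Suppose that
\begin{equation}\label{eq:split}
\text{every $\Pi_k$ is a direct sum according to these classes.}
\end{equation}
Then the projection of $\Pi$ onto one class descends along each $Q(k)^n$. By Corollary \ref{cor:desc} there is only one class $C'$, and so $\tau=f_{C'}$. Note that \eqref{eq:split} holds by (U1) if all coefficients of $\tau$ are $1$.

Now let $C$ be a flip class, with data as in Lemma \ref{lem:ice}. Divide by $U=\prod Q(b)^{\lfloor\mu_b/2\rfloor}$, shifting the $c_z$ so that $a,\bar a$ are unchanged. Then all $\mu_b\in\{0,1\}$. Let $P$ be the set of monomials of this weight with all $a_z,\bar a_z\ge0$. Its elements have simple poles, and $b$ is a pole exactly when $\Sigma_b=0$. So $P$ is closed under flips. The component $\widetilde C$ containing $U^{-1}C$ is finite. Indeed, a flip at $b$ requires $a_{b_N}=0$ and changes $a$ only at $b_E,b_W$, so by descending induction on the size only finitely many sites are ever flipped.

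Let $\tau$ be an irreducible occurring in $f_{\widetilde C}$. Its terms lie in $P$ by Proposition \ref{prop:val}. Suppose that two distinct terms have the same $\gamma_j$ for all $j\ne k$. By Lemma \ref{lem:gamma} they differ exactly in $a$ at $k_E,k_W$ and in $\bar a$ at $k_N,k_S$. Since $a_z+\bar a_z\le1$, we get $\Sigma_k=0$, so they form a pair. The constituents of $\Pi_k$ are $Q(j)$-scalar for $j\ne k$, by Lemmas \ref{lem:pair} and \ref{lem:sign}(3). Lemma \ref{lem:sign}(4) therefore gives \eqref{eq:split} for large $n$. So $\tau$ is a single class. Distinct classes are disjoint, hence $f_{\widetilde C}=\tau$.

Finally, $Uf_{\widetilde C}$ is the class of a module, it has simple poles, and its coefficients are $1$. So each of its constituents is a single flip class. One of them is $f_C$.
\end{proof}

\section{Unitary representations}\label{sec:unit}
Fix an irreducible $\pi$ with coordinates in $J$. In all modules below, the layers other than $\ka$ involve only vertices in $V^+$. The irreducibility statements in this section follow from Proposition \ref{prop:sep} and Theorem \ref{thm:A}. For example, multiplying a flip class in an interior layer by a power of $Q(k)$ gives a flip class, as long as $k$ is a pole neither before nor after. For $k\in V^+$ this preserves the image of $\iota$.

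\subsection{Modules without poles}
To \emph{move} a factor $Q_x(k)$ means to vary $x$ continuously. We never place two equal factors at their far end.

\begin{lem}\label{lem:stable}
Let $V'$ be $V$ or $V^+$.
\begin{enumerate}
\item Let $s\in\cK_\ka^J$ be a flip class without poles in $V'$. A product of $s$ and effective monomials supported on $V'$, one in each layer, is unitary if and only if $s$ is.
\item Let $\sigma$ be the product of the $\St_x(k)^n$ over all $k\in V'$ and all $x$ among $\ka$ and the layers of $\pi$, omitting far ends. For large $n$, every constituent of $\sigma\rtimes\pi$ is unitary.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Move each factor to its home. The module stays irreducible, and (U3) and (U2) apply.

(2) The factor of $\pi$ in $\cK_\ka$ occurs in a product of some $X_{ab}$ and a relative discrete series $\delta$. So the factor $s$ of a constituent occurs in a product of some $Q_\ka(k)$ and $\delta$. Moving these minors from their homes to $\ka$, we see by (U3) that $s$ is unitary. It is a flip class by Lemma \ref{lem:far}, and (1) applies.
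\end{proof}

\subsection{Modules with one pole}
\begin{prop}\label{prop:one}
Let $Y$ be an irreducible module with simple poles, whose only pole in $V^+$ is the vertex $k\in V$ in the layer $x$. Suppose that the constituents of $\St_x(k)\rtimes Y$ are unitary. Then $Y$ is unitary if and only if the exponents of $Q_{x'}(k)$ in the layers $x'$ beyond $x$ have even sum.
\end{prop}
These exponents are constant on each class, since no flip near $k$ occurs in those layers. The hypothesis holds automatically if $Y$ is unitary.
\begin{proof}
If $x$ is interior, then $Y=Q'_x(k)\rho$, where $\rho$ has no pole in $V^+$. If $x$ is an end layer, we reduce to this form as follows. Let $z$ be a face at $k$. Move $Q(z)$ from its home to $x$. By (U3), if $Y$ is unitary then so are the constituents of $Q_x(z)Y$. One of them is the pair with the exponent at $z$ reversed. Repeating the operation gives back $Y$, times unitary characters. By (U2), unitarity therefore does not depend on the exponents at the faces of $k$, and we choose those of $Q'_x(k)$.

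Write $\rho$ as a product of minors and a class $s\in\cK_\ka^J$ with exponent $0$ at $k$. The class $s$ is unitary by the hypothesis and Lemma \ref{lem:stable}(1). Each factor $Q(j)$ with $j\ne k$ can be moved home and removed. So can each factor $Q(k)$ that is not beyond $x$. The remaining factors can be moved to a common interior point $x'\ne\ka$ beyond $x$, and removed in pairs by (G1). All modules on the way are irreducible. We are left with $Q'_x(k)s$ if the sum is even, and with $Q'_x(k)Q_{x'}(k)s$ if it is odd.

In the first case, move $Q'(k)$ to the far end, where it has the class of $Q(k)$, and move it back home as $Q(k)$. The module stays irreducible, so it is unitary.

In the second case consider $Y_t=Q'_t(k)\times Q_{x'}(k)\rtimes s$. By the first case it is unitary for $t$ just beyond $x'$. Its Hermitian form is given by a product of four intertwining operators. Two of them replace one character by its Hermitian dual, and one exchanges characters whose rows lie in different cosets. These three are invertible near $t=x'$. The fourth is the operator in (G2). So the Jantzen filtration at $x'$ has nonzero levels $0$ and $1$. Across $x'$ the form changes sign on level $1$ and keeps it on level $0$ \cite[\S3]{Vo84}. Hence $Y_t$ is not unitary on the other side of $x'$, which contains $x$.
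\end{proof}

\subsection{The unitary dual}
\begin{thm}\label{thm:main}
The module $\pi$ is unitary if and only if every $\pi_x$ has simple poles and the parity rule holds.
\end{thm}
\begin{proof}
Let $\Pi$ and $\Pi^-$ be the modules in Lemma \ref{lem:stable}(2) for $V^+$ and $V$. Let $\Pi_{x,k}$ be obtained from $\Pi$ by omitting the factors $\St_x(k)$. Note that Stein factors change exponents by even numbers.

($\Rightarrow$). Suppose that $\pi_x$ has a pole of order $e\ge2$ at $k$. By Lemma \ref{lem:far}, $k\in V$. Some constituent $Y$ of the unitary module $\Pi_{x,k}$ has this pole, and no other pole in $V^+$. Let $t$ be close to $x$, on either side. The module $Q_t(k)^2Y$ is unitary by (G1). Moving one of the two factors to $x$, we find that $Q_t(k)Y'$ is unitary for each constituent $Y'$ of $Q_x(k)Y$. We can choose $Y'$ with a pole of order $e-1$. Repeating this, we may assume that $e=2$.

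If $x$ is interior, then $Q_t(k)Y'$ is unitary for $t$ on both sides of $x$. If $x$ is an end layer, then both $Y'$ and $Q_t(k)Y'$ are unitary. Either statement contradicts Proposition \ref{prop:one}. So all poles are simple. The parity rule for $k\in V$ is now Proposition \ref{prop:one}, applied to the constituents of $\Pi_{x,k}$. For $k\notin V$ it is vacuous.

($\Leftarrow$). By Theorem \ref{thm:A}, $\pi_x=f_{C_x}$. So $\Pi$, $\Pi^-$ and the $\Pi_{x,k}$ are multiplicity free, and they are orthogonal sums of irreducibles. Each family $(m_x)\in\prod C_x$ belongs to one constituent of $\Pi$. On that constituent the induced form is definite by Lemma \ref{lem:stable}(2), so it has a sign.

We claim that a flip at $k$ in the layer $x$ preserves this sign. If $k\in V$, the two families belong to one constituent of $\Pi_{x,k}$, which is unitary by Proposition \ref{prop:one}. If $k\notin V$, they belong to one constituent of $\Pi^-$, which is unitary by Lemma \ref{lem:stable}(2). In both cases the claim follows from (U2). Since the $C_x$ are connected, the form on $\Pi$ is definite. So $\pi$ is unitary by (U2).
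\end{proof}

Let $\lambda$ be a multiset of $N$ real numbers, and choose $J\supset\lambda$ and $L,L'$ as in \S\ref{ssec:special}. A family of flip classes $(C_x)$ has \emph{type} $\lambda$ if the following hold:
\begin{itemize}
\item for $x\ne\ka$, the weight of $C_x$ is the part of $\lambda$ in $\pm x+\bZ$;
\item the weight of $C_\ka$ is the part of $\lambda$ in $\pm\ka+\bZ$, together with $L$ and $L'$;
\item $h_{\min L,\max L}\ge1$ and $h_{\min L',\max L'}\ge1$ on $C_\ka$.
\end{itemize}

\begin{cor}\label{cor:dual}
The assignment $\pi_x=f_{C_x}$ is a bijection from the families of type $\lambda$ that satisfy the parity rule to the irreducible unitary modules with infinitesimal character $\lambda$.
\end{cor}
\begin{proof}
By Proposition \ref{prop:val}(1), the last condition says that $f_{C_\ka}$ is alternating in $L$ and in $L'$. Now combine Propositions \ref{prop:sep} and \ref{prop:iota} with Theorems \ref{thm:A} and \ref{thm:main}.
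\end{proof}

\begin{eg}
Let $p=q=1$ and $\pi=X_{ab}\cdot\mathbf 1$, with $a,b$ in a layer $x\ne\ka$. Then $\pi_\ka$ is the minor on $L\times L'$. Its terms are the tilings of a truncated Aztec diamond \cite{KW17}, and every vertex of $V$ is a pole of one of them. The parity rule forces $X_{ab}$ to be a single $Q_x(k)$, with $x$ not beyond $\ka$. This means $|a-b|<2\ka$ if $a+b$ is even, and $|a-b|<1-2\ka$ if $a+b$ is odd. These are the complementary series of \cite{Pu64}.
\end{eg}

\appendix
\section{Proof of Theorem \ref{thm:desc}}\label{sec:app}
Let $n$ be the size of $\sigma$. Write the Hermitian spaces of $\sigma\rtimes X$ and $\sigma'\times\sigma\rtimes X$ as $\mathsf V=F\oplus\mathsf V_0\oplus F^*$ and $F'\oplus\mathsf V\oplus F'^*$, with $F,F'$ isotropic of dimension $n$. Let $G\subset G'$ be their groups, and let $P\subset G$ be the stabilizer of $F$. Let $\bar N\subset\bar N'$ be the unipotent radicals opposite to $P$ and to the stabilizer of $F'\oplus F$. We work with smooth vectors, realized as right-equivariant functions; $\phi$ is continuous on them \cite{Wa92}.

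For $Z\in\operatorname{Hom}(F',F)$ put $\ell_Z=\exp Z\in\GL(F'\oplus F)$. In the coordinate $Z$, the submodule $M$ is generated by $\mu_0=\det(1+ZZ^*)^{1-n}$. It is annihilated by the intertwining operators $\Omega=\det\partial_Z$ and $\bar\Omega=\det\partial_{\bar Z}$. For minors $\Delta,\Delta'$ of size $j$, the expansion of \cite{FK90} gives
\[
\Delta(\partial_Z)\Delta'(\partial_{\bar Z})\mu_0(0)=\delta_{\Delta,\Delta'}\,c_j\,(n-1)(n-2)\cdots(n-j),\qquad c_j\ne0.
\]
Taking $j=n-1$, we find $\mu_i\in M$ with $\Omega(Z_{l1}\mu_i)(0)=\delta_{il}$.

Let $\Lambda(f)=(\phi f)(1)$, a distribution on $G/P$. For $\Phi\in M\rtimes X$, the function $(1\rtimes\phi)\Phi$ lies in $M\rtimes X$. Therefore
\begin{equation}\label{eq:kill}
\Lambda\big(g\mapsto\Omega\,\Phi(\ell_Zg)|_{Z=0}\big)=0.
\end{equation}
Take $\Phi(\bar n\ell_Z)=\psi'(\bar n)\mu_i(Z)v$ on the big cell, with $\psi'\in C_c^\infty(\bar N')$ and $v\in X$. We choose $\psi'$ as follows.

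Let $e_l$ and $f_l$ be the bases of $F'$ and $F$. Let $\xi$ be a linear form on $\mathsf V_0\oplus F^*$, extended by zero on the other summands. The functions $c_l(\bar n)=\xi(\bar nf_l)$, for varying $\xi$ and $l$, embed $\bar N$ in a vector space and vanish at $1$. They extend to $\bar N'$, and define a retraction $\mathrm{pr}:\bar N'\to\bar N$. For $\bar n\in\bar N$ we have
\[
\mathrm{pr}(\ell_Z\bar n\ell_Z^{-1})=\bar n,\qquad \xi(\ell_Z\bar n\ell_Z^{-1}e_1)=-\sum_lZ_{l1}c_l(\bar n).
\]
Given $\psi\in C_c^\infty(\bar N)$, let $\psi'(\bar n)$ equal $-\xi(\bar ne_1)\psi(\mathrm{pr}\,\bar n)$ near $\bar N$. Then \eqref{eq:kill} says that $\Lambda(c_i\psi v)=0$. In the same way, $\bar\Omega$ gives $\Lambda(\bar c_i\psi v)=0$.

The functions $c_i,\bar c_i$ generate the ideal of the point $1\in\bar N$. So on the big cell, $\Lambda$ factors through evaluation at $1$. The support of $\Lambda$ is $P$-stable, and every $P$-orbit meets the big cell. Hence $\Lambda(f)=\phi_0(f(1))$ for all $f$, and equivariance gives $\phi_0\in\End X$ and $\phi=1\rtimes\phi_0$.\qed

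\begin{thebibliography}{HJLLZ24}
\bibitem[ALTV20]{ALTV20} J. Adams, M. van Leeuwen, P. Trapa, D. Vogan, \emph{Unitary representations of real reductive groups}, Ast\'erisque 417 (2020).
\bibitem[AM25]{AM25} H. Atobe, A. M\'inguez, \emph{Unitary dual of $p$-adic split $\mathrm{SO}_{2n+1}$ and $\mathrm{Sp}_{2n}$: the good parity case (and slightly beyond)}, arXiv:2505.09991.
\bibitem[Ba89]{Ba89} D. Barbasch, \emph{The unitary dual for complex classical Lie groups}, Invent. Math. 96 (1989).
\bibitem[BB93]{BB93} A. Beilinson, J. Bernstein, \emph{A proof of Jantzen conjectures}, Adv. Soviet Math. 16 (1993).
\bibitem[Br06]{Br06} J. Brundan, \emph{Dual canonical bases and Kazhdan--Lusztig polynomials}, J. Algebra 306 (2006).
\bibitem[BK08]{BK08} J. Brundan, A. Kleshchev, \emph{Representations of shifted Yangians and finite $W$-algebras}, Mem. Amer. Math. Soc. 196 (2008).
\bibitem[CR08]{CR08} J. Chuang, R. Rouquier, \emph{Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification}, Ann. of Math. 167 (2008).
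\bibitem[EHW83]{EHW83} T. Enright, R. Howe, N. Wallach, \emph{A classification of unitary highest weight modules}, Progr. Math. 40 (1983).
\bibitem[FK90]{FK90} J. Faraut, A. Kor\'anyi, \emph{Function spaces and reproducing kernels on bounded symmetric domains}, J. Funct. Anal. 88 (1990).
\bibitem[HJLLZ24]{HJLLZ24} A. Hazeltine, D. Jiang, B. Liu, C.-H. Lo, Q. Zhang, \emph{On Arthur representations and the unitary dual}, arXiv:2410.11806.
\bibitem[HMSW87]{HMSW87} H. Hecht, D. Mili\v ci\'c, W. Schmid, J. Wolf, \emph{Localization and standard modules for real semisimple Lie groups I}, Invent. Math. 90 (1987).
\bibitem[HL10]{HL10} D. Hernandez, B. Leclerc, \emph{Cluster algebras and quantum affine algebras}, Duke Math. J. 154 (2010).
\bibitem[Ja83]{Ja83} H. P. Jakobsen, \emph{Hermitian symmetric spaces and their unitary highest weight modules}, J. Funct. Anal. 52 (1983).
\bibitem[KKKO18]{KKKO18} S.-J. Kang, M. Kashiwara, M. Kim, S.-j. Oh, \emph{Monoidal categorification of cluster algebras}, J. Amer. Math. Soc. 31 (2018).
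\bibitem[KK19]{KK19} M. Kashiwara, M. Kim, \emph{Laurent phenomenon and simple modules of quiver Hecke algebras}, Compos. Math. 155 (2019).
\bibitem[KP14]{KP14} R. Kenyon, R. Pemantle, \emph{Principal minors and rhombus tilings}, J. Phys. A 47 (2014).
\bibitem[KW17]{KW17} R. Kenyon, D. Wilson, \emph{The space of circular planar electrical networks}, SIAM J. Discrete Math. 31 (2017).
\bibitem[Kn86]{Kn86} A. Knapp, \emph{Representation theory of semisimple groups}, Princeton Univ. Press, 1986.
\bibitem[KS82]{KS82} A. Knapp, B. Speh, \emph{Irreducible unitary representations of $\mathrm{SU}(2,2)$}, J. Funct. Anal. 45 (1982).
\bibitem[Kr73]{Kr73} H. Kraljevi\'c, \emph{Representations of the universal covering group of the group $\mathrm{SU}(n,1)$}, Glasnik Mat. 8 (1973).
\bibitem[LMT04]{LMT04} E. Lapid, G. Mui\'c, M. Tadi\'c, \emph{On the generic unitary dual of quasisplit classical groups}, Int. Math. Res. Not. (2004).
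\bibitem[LP26]{LP26} K. Lu, Y.-N. Peng, \emph{Representations of shifted super Yangians and finite $W$-superalgebras of type A}, arXiv:2603.07541.
\bibitem[Pu64]{Pu64} L. Puk\'anszky, \emph{The Plancherel formula for the universal covering group of $\mathrm{SL}(R,2)$}, Math. Ann. 156 (1964).
\bibitem[Sa93]{Sa93} S. Sahi, \emph{Unitary representations on the Shilov boundary of a symmetric tube domain}, Contemp. Math. 145 (1993).
\bibitem[Sa95]{Sa95} S. Sahi, \emph{Jordan algebras and degenerate principal series}, J. Reine Angew. Math. 462 (1995).
\bibitem[Sc06]{Sc06} J. Scott, \emph{Grassmannians and cluster algebras}, Proc. London Math. Soc. 92 (2006).
\bibitem[Tr01]{Tr01} P. Trapa, \emph{Annihilators and associated varieties of $A_{\mathfrak q}(\lambda)$ modules for $\rU(p,q)$}, Compos. Math. 129 (2001).
\bibitem[Vo84]{Vo84} D. Vogan, \emph{Unitarizability of certain series of representations}, Ann. of Math. 120 (1984).
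\bibitem[Vo86]{Vo86} D. Vogan, \emph{The unitary dual of $\GL(n)$ over an archimedean field}, Invent. Math. 83 (1986).
\bibitem[Wa92]{Wa92} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.
\bibitem[Wo74]{Wo74} J. Wolf, \emph{Unitary representations on partially holomorphic cohomology spaces}, Mem. Amer. Math. Soc. 138 (1974).
\bibitem[Wo22]{Wo22} K. D. Wong, \emph{On some conjectures of the unitary dual of $\rU(p,q)$}, arXiv:2210.08684.
\bibitem[Ya97]{Ya97} A. Yamamoto, \emph{Orbits in the flag variety and images of the moment map for classical groups I}, Represent. Theory 1 (1997).
\end{thebibliography}
\end{document}
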